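\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bsl}{\backslash}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
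\numberwithin{equation}{section}

\title[The threshold for equidistribution in high dimension]{The threshold for equidistribution of Hecke points and primitive rational points in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hecke orbits equidistribute in the space of $d$-dimensional unimodular lattices uniformly in $d$, and essentially as soon as they have enough points. As $d\to\infty$, a random member of a Hecke orbit of $\Z^d$ of cardinality $D$ can be turned into a Haar-random lattice by a linear map $I+o(1)$ if and only if $D^{1/d^2}/\sqrt d\to\infty$. For instance, the threshold for $q$-ary lattices of rate $1/2$ is $q=d^2$. We deduce a version, uniform in the dimension, of the joint equidistribution of primitive rational points on expanding horospheres. The proof rests on a density theorem for the automorphic spectrum of $\GL_d$ with absolute constants, which we derive from a bound for the $d$th moment of a theta series. As an application, we find the diameter of random Cayley graphs of abelian groups with a growing number of generators.
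\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many arithmetic families of lattices are known to become Haar-random in a limit. The basic example is the family of sublattices of $\Z^d$ with a prescribed quotient, whose equidistribution was proved, with a rate, by Clozel, Oh and Ullmo \cite{COU}; see also Goldstein and Mayer \cite{GM}. A finer example comes from the primitive rational points of denominator $q$ on an expanding horosphere. Marklof \cite{Mar} treated these on average over $q$, and Einsiedler, Mozes, Shah and Shapira \cite{EMSS} removed the average. El-Baz, Huang and Lee \cite{EHL} obtained a power saving in $q$ for one family of horospheres, and El-Baz, Lee and Str\"ombergsson \cite{ELS} extended this to the others considered in \cite{EMSS}.

In all these theorems the dimension is fixed. Yet the same families are often used with a dimension that grows. The $q$-ary lattices of Ajtai \cite{Ajt} and Regev \cite{Reg} have a modulus which is only polynomial in $d$, and it is customary to predict their geometry from that of a Haar-random lattice. In this paper we determine when such a family is in fact close to Haar measure.

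Let $G=\SL_d(\R)$, let $X=\SL_d(\Z)\bsl G$ be the space of lattices $\Z^dg$ of covolume one, and let $\mu$ be its invariant probability measure. We write $[L]\in X$ for the rescaling of a lattice $L\subset\R^d$ and $L^*$ for the dual lattice. Throughout, $A$ is a finite abelian group which can be generated by $d$ elements. The \emph{Hecke orbit} of type $A$ of $\Lambda\in X$ is
\[
\cO_A(\Lambda)=\{[L]\,:\,L\subset\Lambda,\ \Lambda/L\cong A\}.
\]
Its cardinality $D=D(A)$ does not depend on $\Lambda$. We call $\Lambda$ \emph{$\kappa$-balanced} if each of $\Lambda$ and $\Lambda^*$ has a basis whose Gram--Schmidt vectors all have length at least $1/\kappa$. Necessarily $\kappa\ge1$, and $\Z^d$ is $1$-balanced. By \cite{LLS}, one can always take $\kappa=d/\ell$, where $\ell$ is the least length of a non-zero vector of $\Lambda$ or $\Lambda^*$.

To measure the scale of equidistribution we add noise. Let $Z$ be a $d\times d$ matrix with independent entries of density $e^{-\pi z^2}$, and for $T>0$ put
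\[
h=I+Z/T,\qquad g_T=(\det h)^{-1/d}h\in G,
\]
with $g_T=I$ if $\det h\le0$. We write $\|\cdot\|$ for the Euclidean operator norm; $\|g_T-I\|$ is typically of order $\sqrt d/T$ when this is small. Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $d\ge C$ and $T\ge C\sqrt d$, let $\Lambda\in X$ be $\kappa$-balanced, and suppose that
\begin{equation}\label{e:hyp}
D(A)\ge(3\kappa^2T)^{d^2+Cd\log d}.
\end{equation}
Then every bounded measurable function $f$ on $X$ satisfies
\[
\bigg|\frac1{D(A)}\sum_{L\in\cO_A(\Lambda)}\E f(Lg_T)-\int_Xf\,d\mu\bigg|\le\frac{\sup|f|}{T}.
\]
\end{theorem}

The noise spreads each point over a set of measure roughly $T^{-d^2}$, so for $\Lambda=\Z^d$ the hypothesis asks for little more than enough points to fill $X$. To make this precise, let $\varepsilon(A)$ be the infimum of those $\varepsilon>0$ for which a uniform $L\in\cO_A(\Z^d)$ and a $\mu$-random $L'$ can be coupled so that, with probability at least $1-\varepsilon$, we have $L'=Lg$ for some $g\in G$ with $\|g-I\|\le\varepsilon$.

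\begin{corollary}\label{cor:threshold}
There is an absolute constant $C$ such that, for all $d\ge C$ and all $A$,
\begin{equation}\label{e:two}
\min\Big\{\frac12,\ \frac{\sqrt d}{14}\,D^{-\frac1{d^2-1}}\Big\}\le\varepsilon(A)\le C\sqrt d\,D^{-\frac1{d^2+Cd\log d}}.
\end{equation}
Along any sequence with $d\to\infty$, we therefore have
\[
\varepsilon(A)\to0\quad\text{if and only if}\quad D^{1/d^2}/\sqrt d\to\infty.
\]
If instead $D^{1/d^2}/\sqrt d\to0$, then for each fixed $B$ the lattices $Lg$ with $L\in\cO_A(\Z^d)$, $g\in G$ and $\|g\|\le B$ form a set of measure $o(1)$.
\end{corollary}

The last assertion shows that the threshold does not move if rotations are ignored, or if a bounded distortion is allowed.

\begin{remark}
For $A=(\Z/q\Z)^m$ with $0<m<d$ one has $q^{m(d-m)}\le D\le q^{m(d-m)+2}$, and the criterion becomes $q^{m(d-m)/d^2}/\sqrt d\to\infty$. Thus $q$-ary lattices with $m=d/2$ are asymptotically Haar-random exactly when $q/d^2\to\infty$. The lattices with quotient $\Z/q\Z$, as in \cite{GM}, are so exactly when $q^{1/d}/\sqrt d\to\infty$.

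The spectral gap alone falls far short of this. For $m=d/2$ it saves about $q^{-d/4}$, while the density of $\Z^dg_T$, suitably truncated, has $L^2$-norm about $T^{d^2/2}$. One would need $q>T^{2d}$, which is not polynomial in $d$.
\end{remark}

We turn to horospheres. Let $Y$ be the orbit of the identity coset in $\SL_{d+1}(\Z)\bsl\SL_{d+1}(\R)$ under the group of matrices $\left(\begin{smallmatrix}g&\xi\\0&1\end{smallmatrix}\right)$, where $g\in G$ and $\xi\in\R^d$. Let $\mu_Y$ be its invariant probability measure. Denote by $\cR_q$ the set of $r\in(\Z/q\Z)^d$ with $\gcd(r,q)=1$, and for $r\in\cR_q$ put
\[
y_r=\SL_{d+1}(\Z)\begin{pmatrix}I&0\\ r/q&1\end{pmatrix}\begin{pmatrix}q^{1/d}I&0\\0&q^{-1}\end{pmatrix}\in Y.
\]
The points $(y_r,r/q)\in Y\times\T^d$ are those studied in \cite{EHL}. Let $\xi,\xi'\in\R^d$ be independent of each other and of $Z$, each distributed as $T^{-1/3}$ times a column of $Z$.

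\begin{theorem}\label{thm:joint}
There is an absolute constant $C$ such that, if $d\ge C$, $T\ge C\sqrt d$ and $q\ge(3T)^{d+C\log d}$, then every bounded measurable function $f$ on $Y\times\T^d$ satisfies
\[
\bigg|\frac1{\#\cR_q}\sum_{r\in\cR_q}\E f\bigg(y_r\begin{pmatrix}g_T&\xi\\0&1\end{pmatrix},\ \frac rq+\xi'\bigg)-\int_{Y\times\T^d}f\,d\mu_Y\,dx\bigg|\le\frac{\sup|f|}T.
\]
\end{theorem}

Joint equidistribution therefore sets in as soon as $q^{1/d}/\sqrt d\to\infty$. By Corollary \ref{cor:threshold}, this condition is already necessary for the projection to $X$. We do not claim that the scale $T^{-1/3}$ in the torus coordinates is optimal, nor that the secondary terms in our exponents are.

\begin{remark}
For fixed $d$, the estimate of \cite{EHL} needs about $2d^2$ derivatives, and so resolves $X$ at a scale $q^{-O(1/d^2)}$. Ours is $q^{-1/(d+C\log d)}$, and the volume bound is $q^{-1/(d+1)}$. In fixed dimension, exponents within a factor $1+O(1/d)$ of the volume bound were obtained by Jana and Kamber \cite{JK} for the action of $\SL_d(\Z[1/p])$ on the symmetric space. Their use of the classification of the discrete spectrum is the closest precedent for ours. In another direction, de Boer, Page, Toma and Wesolowski \cite{BPTW} prove explicit Hecke equidistribution for module lattices, and apply it in fixed rank over number fields of growing degree. What is new here is the threshold in growing rank, together with its validity for every type $A$.
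\end{remark}

Marklof and Str\"ombergsson \cite{MS} found the limit law of the diameter of a random circulant graph of fixed degree. It was extended to other abelian groups by Shapira and Zuck \cite{SZ} and given a rate in \cite{EHL}. Our results allow the degree to grow, a regime in which typical distances were studied by Hermon and Olesker-Taylor \cite{HOT}. Write $\diam(A,d)$ for the diameter of the undirected Cayley graph of $A$ with respect to a uniformly random generating $d$-tuple.

\begin{corollary}\label{cor:diam}
If $d\to\infty$ and $D(A)^{1/d^2}/d\to\infty$, then
\[
\frac{\diam(A,d)}{d\,|A|^{1/d}}\longrightarrow\frac1{2e}\qquad\text{in probability}.
\]
\end{corollary}

A quantitative comparison with the Haar model is given in Corollary \ref{cor:diam2}.

The proof of Theorem \ref{thm:main} splits $L^2(X)$ into $d$ pieces, indexed by an integer $k$ which we call the depth. On the $k$th piece we play a Hecke bound of about $D^{-k/2d}$ against an $L^2$-norm of about $T^{kd/2}$. The two balance at $D=T^{d^2}$ for all $k$ at once. In more detail:
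\begin{itemize}
\item in Section \ref{sec:moment} we bound the $d$th moment of the theta series of the lattices attached to $\cR_q$. This is the main new estimate;
\item in Section \ref{sec:spec} we bound every Hecke eigenvalue from above in terms of the depth, and the eigenvalues for cyclic $A$ from below;
\item in Section \ref{sec:main} we use the cyclic operators as amplifiers, in the manner of Sarnak and Xue \cite{SX}, to bound the mass of each depth. In this way the primitive rational points control all Hecke orbits. The torus coordinates are then handled by Weil's bound, as in \cite{EHL}.
\end{itemize}
From now on $d$ is larger than a suitable absolute constant, and \emph{all implied constants are absolute}.

\section{Theta series of primitive rational points}\label{sec:moment}

In this section a lattice is a discrete subgroup of a Euclidean space, not necessarily of full rank. Put $\rho_t(v)=e^{-\pi|v|^2/t^2}$ and $\rho_t(K)=\sum_{v\in K}\rho_t(v)$. For a lattice $K$ of rank $j$, Poisson summation gives the familiar inequalities (see \cite{Ban})
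\begin{equation}\label{e:ban}
\rho_t(K+x)\le\rho_t(K),\qquad\rho_t(K)\le(t/s)^j\rho_s(K)\quad(t\ge s>0).
\end{equation}
Let $\vartheta=\rho_1(\Z)=1.086\ldots$, so that $\vartheta^2<6/5$. We call a lattice \emph{sparse} if it has a basis whose Gram--Schmidt vectors have length at least $1$. A sparse lattice has covolume at least $1$ in its span.

\begin{lemma}\label{lem:sparse}
Let $\Omega$ be a sparse lattice of rank $d$, and let $K\subset\Omega$ be a subgroup of rank $j$.
\begin{enumerate}
\item $K$ is sparse.
\item $\rho_t(K\otimes L)\le\rho_t(L)^j$ for every lattice $L$ and every $t>0$. In particular, $\rho_t(K)\le(\vartheta t)^j$ for $t\ge1$.
\item $\sum_{v\in\Omega}|v|\rho_t(v)\le2\sqrt d\,t\,(\vartheta t)^d$ for $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $V_i$ be the span of the first $i$ vectors in the given basis of $\Omega$. The group $K$ has a basis $b_1,\dots,b_j$ with $b_l\in V_{i_l}\setminus V_{i_l-1}$ and $i_1<\dots<i_j$. The distance from $b_l$ to the span of its predecessors is at least its distance to $V_{i_l-1}$, which is at least $1$.

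(2) Let $\tilde b_i$ and $c_{li}$ be the Gram--Schmidt vectors and coefficients of this basis. Then
\[
\Big|\sum_ib_i\otimes v_i\Big|^2=\sum_i|\tilde b_i|^2\,\Big|v_i+\sum_{l>i}c_{li}v_l\Big|^2.
\]
Sum over $v_1,v_2,\ldots\in L$ in this order, using \eqref{e:ban} each time. The second assertion is the case $L=\Z$, again combined with \eqref{e:ban}.

(3) We have $|v|\le\sqrt d\,t\,e^{\pi|v|^2/(dt^2)}$. Apply (2) with $t(1-1/d)^{-1/2}$ in place of $t$, and note that $(1-1/d)^{-d/2}\le2$.
\end{proof}

Fix a sparse lattice $\Omega$ of rank $d$, and let $K$ be uniformly distributed among its sublattices with quotient $\Z/q\Z$. Equivalently, $K$ is the kernel of a uniformly random surjection $\Omega\to\Z/q\Z$. For $\Omega=\Z^d$ this is the lattice $\{z:z\cdot r\equiv0\pmod q\}$ with $r$ uniform in $\cR_q$. The number of surjections is
\begin{equation}\label{e:Rq}
\#\cR_q=q^d\prod_{p\mid q}(1-p^{-d})\ge q^d/2,
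\end{equation}
and $D(\Z/q\Z)=\#\cR_q/\varphi(q)\ge q^{d-1}$.

\begin{lemma}\label{lem:prob}
If $b_1,\dots,b_j\in\Omega$ are linearly independent, then
\[
\Prob(b_1,\dots,b_j\in K)\le2q^{-j}|b_1|\cdots|b_j|.
\]
\end{lemma}

\begin{proof}
The quotient $\Omega/\langle b_1,\dots,b_j\rangle$ is isomorphic to $\Z^{d-j}\oplus F$. Here $|F|$ is the index of $\langle b_1,\dots,b_j\rangle$ in the intersection of its span with $\Omega$. That intersection has covolume at least $1$, so $|F|\le\prod|b_i|$ by Hadamard's inequality. The quotient thus has at most $q^{d-j}\prod|b_i|$ homomorphisms to $\Z/q\Z$, and we conclude by \eqref{e:Rq}.
\end{proof}

\begin{proposition}\label{prop:moment}
If $S>1$ and $q\ge60d^3S^2(6S/5)^d$, then $\E\,\rho_S(K)^d\le11$.
\end{proposition}

The exponent $d$ is critical: the corresponding moment for Haar measure is infinite. If the power is expanded as in Rogers' formula \cite{Rog}, the difficulty lies in the linearly dependent tuples. We avoid them by describing $K$ through independent vectors drawn from narrower Gaussians. The idea is related to the swapping method of Kahn, Koml\'os and Szemer\'edi \cite{KKS}, which was applied to matrices of large corank in \cite{HKSS}.

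\begin{proof}
Put $\beta=1+1/d$. Let $\cG$ consist of $S$ and the numbers $1,\beta,\beta^2,\dots$ that are less than $S$; then $\#\cG\le2+2d\log S\le2dS$. Fix $K$ for the moment. For $0\le j\le d$ let
\[
m_j(t)=\sup\{\rho_t(K\cap W)\,:\,W\text{ a subspace of dimension at most }j\}\ge1.
\]
For $1\le i\le d$, let $t_i$ be the least $t\in\cG$ with $\rho_t(K)>\beta m_{i-1}(t)$, and put $t_i=\infty$ if there is none. Since $m_j(t)$ increases with $j$, we have $t_1\le\dots\le t_d$. Write $j(t)=\#\{i:t_i\le t\}$. By construction, $\rho_t(K)\le\beta m_{j(t)}(t)$ for every $t\in\cG$. Hence \eqref{e:ban} and Lemma \ref{lem:sparse} give, for $t\in\cG$ and $s\le t$,
\begin{equation}\label{e:steps}
\rho_t(K)\le\beta(\vartheta t)^{j(t)},\qquad\rho_t(K)\le\beta(t/s)^{j(t)}\rho_s(K).
\end{equation}

We claim that
\begin{equation}\label{e:minima}
\rho_t(K)\le\beta\prod_{i\le j(t)}\frac{\beta^2\vartheta t}{t_i}\qquad(t\in\cG),
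\end{equation}
and argue by induction on $j=j(t)$. If $j=0$ or $t_j=1$, this follows from the first bound in \eqref{e:steps}. Otherwise let $s$ be the predecessor of $t_j$ in $\cG$. Then $j'=j(s)<j$, and $t_i=t_j\le\beta s$ for $j'<i\le j$. The second bound in \eqref{e:steps} and the inductive hypothesis yield
\[
\rho_t(K)\le\beta^2\prod_{i\le j'}\frac{\beta^2\vartheta t}{t_i}\prod_{j'<i\le j}\frac{\beta t}{t_i}.
\]
This implies \eqref{e:minima}, because the last product is not empty.

Now let $j=j(S)$. For $i\le j$, the $\rho_{t_i}$-mass of $K$ outside any subspace of dimension $i-1$ is at least $\rho_{t_i}(K)-m_{i-1}(t_i)\ge1/d$. Choosing vectors one after another, we get
\[
\sum_{\substack{b_1,\dots,b_j\in K\\ \text{independent}}}\ \prod_{i\le j}d\,\rho_{t_i}(b_i)\ge1.
\]
Multiply this by the $d$th power of \eqref{e:minima} at $t=S$, and then sum over all possible values of $j$ and of the $t_i$. The result is
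\[
\rho_S(K)^d\le e\sum_{j=0}^d\ \sum_{t_1,\dots,t_j\in\cG}\ \sum_{\substack{b_1,\dots,b_j\in K\\ \text{independent}}}\ \prod_{i\le j}e^2d\Big(\frac{\vartheta S}{t_i}\Big)^d\rho_{t_i}(b_i).
\]
On the right, $K$ appears only through the conditions $b_i\in K$. Lemmas \ref{lem:prob} and \ref{lem:sparse}(3) therefore give $\E\,\rho_S(K)^d\le2e\sum_{j\ge0}x^j$, where
\[
x=\frac{e^2d}q\sum_{t\in\cG}\Big(\frac{\vartheta S}t\Big)^d\,2\sqrt d\,t\,(\vartheta t)^d\le\frac{4e^2d^{5/2}S^2(\vartheta^2S)^d}q\le\frac12.
\]
As $4e<11$, the proposition follows.
\end{proof}

\section{Spectral analysis on the space of lattices}\label{sec:spec}

Let $\cT_Af(L)$ be the average of $f$ over $\cO_A(L)$, and abbreviate $\cT_q=\cT_{\Z/q\Z}$. The adjoint $\cT_A^*$ averages over the superlattices with quotient $A$. Both operators commute with right translations and are contractions on $L^1(X)$ and $L^2(X)$.

We identify $L^2(X)$ with the space of $\GL_d(\widehat\Z)$-fixed vectors in $L^2(\R_{>0}\GL_d(\Q)\bsl\GL_d(\A))$. By the theorems of Langlands \cite{Lan} and M\oe glin--Waldspurger \cite{MW}, the latter space is a direct integral of unitarily induced representations
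\begin{equation}\label{e:pi}
\pi=\Ind_{P(\A)}^{\GL_d(\A)}(\pi_1\otimes\dots\otimes\pi_m).
\end{equation}
Here $P$ has diagonal blocks of sizes $a_ib_i$, and $\pi_i$ is the discrete automorphic representation attached to an integer $b_i\ge1$ and a unitary cuspidal representation $\sigma_i$ of $\GL_{a_i}(\A)$. Only those $\pi$ for which all $\sigma_i$ are unramified at every prime contribute to $L^2(X)$. The Satake parameters $\alpha_1,\dots,\alpha_d$ of such a $\pi$ at $p$ are
\begin{equation}\label{e:satake}
\beta_{ij}\,p^{\frac{b_i+1}2-l}\qquad(1\le i\le m,\ 1\le j\le a_i,\ 1\le l\le b_i),
\end{equation}
where the $\beta_{ij}$ are the Satake parameters of $\sigma_i$. They satisfy $\prod_j|\beta_{ij}|=1$ and, by Jacquet and Shalika \cite{JS}, $p^{-1/2}\le|\beta_{ij}|\le p^{1/2}$. If $a_i=1$, then $\pi_i=|\det|^{-it}$ and $\beta_{i1}=p^{it}$ for a real number $t$ independent of $p$.

We define the \emph{depth} of $\pi$ to be
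\[
k=d-b,\qquad\text{where }b=\max_ib_i,
\]
and let $P_k$ be the orthogonal projection of $L^2(X)$ onto the part of depth $k$. The range of $P_0$ consists of the constants. If $k<d/2$, there is a unique index $i$ with $b_i=b$, and it has $a_i=1$. We then write $t(\pi)$ for the corresponding real number.

The operator $\cT_A$ acts on the component \eqref{e:pi} by a scalar $\lambda_\pi(A)$, which is a product over primes. If the $p$-part of $A$ is $\bigoplus_i\Z/p^{n_i}\Z$ with $n=(n_1\ge\dots\ge n_d\ge0)$, the factors at $p$ of $\lambda_\pi(A)$ and of $D(A)$ are
\begin{equation}\label{e:HL}
\frac{H_n(\alpha_1,\dots,\alpha_d)}{H_n(p^{w_d})}\qquad\text{and}\qquad D_p=p^{\langle w_d,n\rangle}H_n(p^{w_d}).
\end{equation}
Here $w_d=(\frac{d-1}2,\frac{d-3}2,\dots,\frac{1-d}2)$, the power $p^{w_d}$ is taken entrywise, and $H_n$ is the Hall--Littlewood polynomial $P_n(\,\cdot\,;p^{-1})$; see \cite[V.3]{Mac}. (The other common convention replaces $\pi$ by its contragredient, which affects nothing below.) By \cite[III.5]{Mac}, the symmetric polynomial $H_n$ is a sum of monomials indexed by the semistandard tableaux of shape $n$, with coefficients in $[0,1]$, and the monomial $x^n$ has coefficient $1$.

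\begin{proposition}\label{prop:upper}
If $\pi$ has depth $k$, then $|\lambda_\pi(A)|^2\le D(A)^{-k/(d+8\log d)}$.
\end{proposition}

\begin{proof}
Fix $p$ and put $\nu=(\log_p|\alpha_i|)_{i\le d}$. For vectors with entries summing to zero, write $\nu\prec\nu'$ if, for every $j$, the sum of the $j$ largest entries of $\nu$ is at most that of $\nu'$. Equivalently, $\nu$ lies in the convex hull of the permutations of $\nu'$. The $j$ largest entries of $w_d$ sum to $j(d-j)/2$.

Suppose that $c_1+c_2+\dots=d$ with all $c_i\le b$. If $0\le j_i\le c_i$ and $\sum j_i=j$, concavity gives
\[
\sum_ij_i(c_i-j_i)\le b\sum_ic_i\,\frac{j_i}{c_i}\Big(1-\frac{j_i}{c_i}\Big)\le\frac bd\,j(d-j).
\]
In other words,
\begin{equation}\label{e:concat}
(w_{c_1},w_{c_2},\dots)\prec\frac bd\,w_d.
\end{equation}
By \eqref{e:satake}, $\nu$ differs from such a concatenation by a vector whose entries lie in $[-\frac12,\frac12]$ and sum to zero. Any $j$ of these entries add up to at most $\frac12\min(j,d-j)\le j(d-j)/d$. Thus
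\begin{equation}\label{e:general}
\nu\prec\frac{b+2}d\,w_d.
\end{equation}

For $k<d/2$ we need slightly more. The part of $\nu$ coming from $\pi_i$ is $\prec w_{a_ib_i}$. This is immediate if $a_i=1$ or $(a_i,b_i)=(2,1)$. In all other cases $b_i+2\le a_ib_i$, and it follows from the proof of \eqref{e:general} applied to $\pi_i$. When $k<d/2$, all the sizes $a_ib_i$ are at most $b$, so \eqref{e:concat} gives $\nu\prec(b/d)w_d$. Using \eqref{e:general} for $k\ge d/2$, we find in every case that
\[
\nu\prec sw_d,\qquad\text{where }1-s=\frac kd\Big(1-\frac4d\Big).
\]

The function $F(x)=H_n(p^x)$ on $\R^d$ is symmetric and log-convex. Therefore
\[
\frac{|H_n(\alpha_1,\dots,\alpha_d)|}{F(w_d)}\le\frac{F(\nu)}{F(w_d)}\le\frac{F(sw_d)}{F(w_d)}\le\Big(\frac{F(0)}{F(w_d)}\Big)^{1-s}.
\]
From $F(w_d)\ge p^{\langle w_d,n\rangle}$ and \eqref{e:HL} we obtain
\begin{equation}\label{e:Dp}
F(w_d)\ge D_p^{1/2},\qquad D_p\ge p^{2\langle w_d,n\rangle}.
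\end{equation}
We count tableaux column by column, using $\binom dj\le d^{2j(d-j)/d}$ and the identity $2\langle w_d,n\rangle=\sum_{j<d}j(d-j)(n_j-n_{j+1})$. This gives
\[
F(0)\le\prod_{j<d}\binom dj^{n_j-n_{j+1}}\le D_p^{2(\log_2d)/d}.
\]
Multiplying over $p$, we arrive at $|\lambda_\pi(A)|^2\le D^{-(1-s)(1-4(\log_2d)/d)}$. Since $4/\log2<8$ and $d$ is large, this suffices.
\end{proof}

We next bound $\lambda_\pi(q)=\lambda_\pi(\Z/q\Z)$ from below. The use of $d$ consecutive powers of a prime in part (2) follows Blomer \cite{Blo}.

\begin{lemma}\label{lem:lower}
Let $\pi$ have depth $k$.
\begin{enumerate}
\item If $k<d/4$, then $\lambda_\pi(p)=p^{it(\pi)-k/2}(1+O(1/p))$ for every prime $p$.
\item Among any $d$ consecutive positive integers there is an $n$ with $|\lambda_\pi(2^n)|\ge4^{-d}\,2^{-nk/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:HL} and \cite[III.2]{Mac}, for an integer $n\ge1$ we have
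\[
\lambda_\pi(p^n)=\frac{p^{-n(d-1)/2}}{1-p^{-d}}\,u_n,\qquad\text{where}\quad\sum_{n\ge0}u_nz^n=\prod_{i=1}^d\frac{1-\alpha_iz/p}{1-\alpha_iz}.
\]
In particular $u_1=(1-1/p)\sum\alpha_i$. In case (1), the largest block contributes $p^{it(\pi)+(b-1)/2}(1+O(1/p))$ to this sum. The other $k$ parameters have modulus at most $p^{k/2}$, and $b-k>d/2$. This proves (1).

For (2), take $p=2$ and let $\alpha_1$ have the largest modulus, so that $|\alpha_1|\ge2^{(b-1)/2}$ by \eqref{e:satake}. Let $N\ge d$ be the largest of the given integers. Multiply the generating series by $\prod_{i\ge2}(1-\alpha_iz)$. The coefficient of $z^N$ in the product is $\alpha_1^N\prod_i(1-\alpha_i/(2\alpha_1))$, whence
\[
2^{-d}|\alpha_1|^N\le\sum_{j=0}^{d-1}\binom{d-1}j|\alpha_1|^j|u_{N-j}|.
\]
So $|u_n|\ge4^{-d}|\alpha_1|^n$ for some $n$ with $N-d<n\le N$.
\end{proof}

Finally, we need to suppress large values of $t(\pi)$. Let $\|\cdot\|_{\rm HS}$ be the Hilbert--Schmidt norm, and let $\Delta=-\sum V^2$, where $V$ runs over an orthonormal basis of $\mathfrak{sl}_d(\R)$. Let $\cE_\tau$ be the average of right translations against the heat kernel of $\Delta$ at time $\tau$, which is a probability measure on $G$. We use two standard facts \cite{Hun,Nel}.
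\begin{itemize}
\item In a unitary representation of $G$, the operator $\Delta$ is essentially self-adjoint on the smooth vectors, and $\cE_\tau=e^{-\tau\Delta}$.
\item In a continuous isometric representation on a Banach space, $\|\cE_\tau v-v\|\le\tau\|\Delta v\|$ for every smooth vector $v$.
\end{itemize}

\begin{lemma}\label{lem:heat}
If $\pi$ has depth less than $d/2$, then $\cE_\tau$ has norm at most $e^{-\tau t(\pi)^2}$ on the archimedean component $\pi_\infty$.
\end{lemma}

\begin{proof}
Let $f$ be a smooth vector in the induced model of $\pi_\infty$, in which $\|f\|^2=\int_{\mathrm O(d)}\|f(o)\|^2\,do$. The positive scalars act trivially, so
\[
\langle\Delta f,f\rangle=\int_{\mathrm O(d)}\sum_V\|(Vf)(o)\|^2\,do,
\]
where $V$ now runs over an orthonormal basis of $\mathfrak{gl}_d(\R)$. For each $o$ the inner sum is independent of the basis. Choose a basis containing $V=o^{-1}Eo$, where $E$ is a diagonal matrix unit in the largest block. The transformation rule of $f$ under $P(\R)$ shows that $(Vf)(o)=(c-it(\pi))f(o)$ with $c$ real. Hence $\langle\Delta f,f\rangle\ge t(\pi)^2\|f\|^2$.
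\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Let $\Lambda\in X$ be $\kappa$-balanced and let $T\ge100\sqrt d$. We set
\[
U=\kappa^2T,\qquad q_0=(1.4\,U)^{d+2},\qquad\cE=\cE_\tau\ \text{ with }\ \tau=T^{-14}.
\]
The matrix $h=I+Z/T$ has density $\Phi_0(h)=T^{d^2}e^{-\pi T^2\|h-I\|_{\rm HS}^2}$ on $\M_d(\R)$. Let $\Phi$ be $\Phi_0$ times the indicator function of the set $\|h-I\|\le1/50$, and let $\psi\,d\mu$ be the image of $\Phi(h)\,dh$ under the map $h\mapsto[\Lambda h]$. We shall use the Gaussian tail bound \cite[Theorem II.13]{DS}, which in our normalisation implies
\begin{equation}\label{e:tail}
\Prob(\|Z\|\ge\sqrt d+s)\le e^{-\pi s^2}\qquad(s\ge0).
\end{equation}

The argument is divided into four propositions. We state them first, deduce the theorems, and then prove them in turn.

\begin{proposition}\label{prop:smooth}
We have $1-\int\psi\,d\mu\ll T^{-2}$ and $\|\psi-\cE\psi\|_1\ll T^{-2}$.
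\end{proposition}

\begin{proposition}\label{prop:second}
We have $\|\psi\|_2\le U^{d^2}$. Moreover, if $q\ge q_0$ and $\cQ$ is any set of integers in $[q,2q]$, then
\[
\Big\|\sum_{m\in\cQ}\cT_m\psi\Big\|_2^2\le66\,d\,q\,\#\cQ.
\]
\end{proposition}

\begin{proposition}[Density theorem]\label{prop:density}
For $1\le k\le d-1$ we have $\|P_k\cE\psi\|_2^2\le(3U)^{k(d+17)}$.
\end{proposition}

The fourth proposition concerns $Y$. A point of $Y$ is a lattice of the form
\[
\{(v,c)\in\R^d\times\R\,:\,v\in L,\ e^{2\pi ic}=\chi(v)\},
\]
where $L\in X$ and $\chi$ belongs to the character group $\widehat L$. In these coordinates $\mu_Y$ is the measure $\mu$ on the base together with Haar measure on each fibre $\widehat L$. The matrix $\left(\begin{smallmatrix}g&\xi\\0&1\end{smallmatrix}\right)$ multiplies $\chi$ by $e_\xi(v)=e^{2\pi iv\cdot\xi}$ and then transports the pair by $g$. Writing $Q=q^{1/d}$, the point $y_r$ is given by
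\begin{equation}\label{e:yr}
L_r=Q(\Z^d+\Z r/q),\qquad\chi_r\big(Q(z+jr/q)\big)=e^{2\pi ij/q}\quad(z\in\Z^d,\ j\in\Z).
\end{equation}
We have $L_{r'}=L_r$ exactly when $r'=ur$ for some $u\in(\Z/q\Z)^\times$. For $u$ uniformly random, let $F_r$ be the density of $(\chi_{ur}e_\xi,\ ur/q+\xi')$ on the torus $\widehat{L_r}\times\T^d$.

\begin{proposition}\label{prop:torus}
If $q\ge T^d$, then the average of $\|F_r-1\|_1$ over $r\in\cR_q$ is $O(T^{-2})$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:joint}]
We may assume $|f|\le1$. The average in Theorem \ref{thm:main} equals $\E\,\cT_Af(\Lambda g_T)$. By Proposition \ref{prop:smooth}, this is
\[
\int_Xf\cdot\cT_A^*\cE\psi\,d\mu+O(T^{-2}),
\]
and the constant component of $\cT_A^*\cE\psi$ is $1+O(T^{-2})$. If $C$ is large, \eqref{e:hyp} implies $D\ge(3U)^{(d+21)(d+8\log d)}$. Propositions \ref{prop:upper} and \ref{prop:density} then give
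\[
\sum_{k\ge1}\|P_k\cT_A^*\cE\psi\|_2^2\le\sum_{k\ge1}(3U)^{-k(d+21)}(3U)^{k(d+17)}\ll T^{-4}.
\]
The error in Theorem \ref{thm:main} is therefore $O(T^{-2})$, which is at most $1/T$ for large $C$.

In Theorem \ref{thm:joint}, the lattice $L_r$ is uniformly distributed on $\cO_A(\Z^d)$ with $A=(\Z/q\Z)^{d-1}$, and $D(A)\ge q^{d-1}$. By Proposition \ref{prop:torus}, we may replace the two torus coordinates by Haar-distributed ones at a cost of $O(T^{-2})$. Transport by $g_T$ respects Haar measure on the fibres. It remains to apply the estimate just proved, with $\kappa=1$, to the fibrewise average of $f$.
\end{proof}

\subsection{Smoothing}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
By \eqref{e:tail}, we have $\|\Phi_0-\Phi\|_1\le e^{-\pi(T/100)^2}\ll T^{-2}$. This gives the first assertion. The group $G$ acts isometrically on $L^1(\M_d(\R))$ by right translations, and the push-forward to $L^1(X)$ is an equivariant contraction. For the second assertion it thus suffices to show that $\|\Delta\Phi_0\|_1\ll T^{12}$.

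Let $\|V\|_{\rm HS}=1$ and put $N=\|h-I\|_{\rm HS}$. Then
\[
\frac{V^2\Phi_0(h)}{\Phi_0(h)}=4\pi^2T^4\langle h-I,hV\rangle^2-2\pi T^2\big(\|hV\|_{\rm HS}^2+\langle h-I,hV^2\rangle\big)\ll T^4(1+N)^4.
\]
As $d\le T^2$, we have $\E N^4\ll d^4/T^4\le T^4$. Hence $\|V^2\Phi_0\|_1\ll T^8$, and $\Delta$ has fewer than $d^2\le T^4$ terms.
\end{proof}

\subsection{The second moment}

Let $dg$ be the Haar measure on $G$ which induces $\mu$. The volume formula of Minkowski and Siegel \cite{Sie} says that Lebesgue measure, in the coordinates $h=ug$ with $u>0$ and $g\in G$, is
\begin{equation}\label{e:siegel}
dh=c_d\,u^{d^2}\,\frac{du}u\,dg,\qquad c_d=d\,\zeta(2)\cdots\zeta(d)\in[d,3d].
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:second}]
Write $\Lambda=\Z^dx$ with $x\in G$, and for now let $q\ge1$ be arbitrary. The measure $\cT_m\psi\,d\mu$ is the image of $\Phi(h)\,dh$ under $h\mapsto[\Lambda'h]$, averaged over the lattices $\Lambda'\supset\Lambda$ with quotient $\Z/m\Z$. There are at least $m^{d-1}$ such lattices. Each has the form $\Z^dM^{-1}x$ for an integer matrix $M$ of determinant $m$, and different lattices correspond to different cosets $M\SL_d(\Z)$. The substitution $h\mapsto M^{-1}xh$ has Jacobian $m^{-d}$. Unfolding by means of \eqref{e:siegel}, we obtain for $L=\Z^dy\in X$
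\[
\cT_m\psi(L)\le3dm\int_0^\infty\sum_{\substack{M\in\M_d(\Z)\\ \det M=m}}\Phi(ux^{-1}My)\,u^{d^2}\,\frac{du}u.
\]
Let $m\in[q,2q]$. Taking determinants, we see that the integrand vanishes unless $0.98\,(2q)^{-1/d}\le u\le1.02\,q^{-1/d}$. This interval has logarithmic length at most $1$.

We now sum over $m$ and forget the determinant. The matrices $x^{-1}My$ with $M\in\M_d(\Z)$ form the lattice $\Lambda^*\otimes L$, which has covolume one and dual $\Lambda\otimes L^*$. Since $\kappa\Lambda$ is sparse, \eqref{e:ban}, Poisson summation and Lemma \ref{lem:sparse}(2) give
\[
u^{d^2}\sum_{M\in\M_d(\Z)}\Phi_0(ux^{-1}My)\le(uT)^{d^2}\rho_{1/(uT)}(\Lambda^*\otimes L)=\rho_{uT}(\Lambda\otimes L^*)\le\rho_{\kappa uT}(L^*)^d.
\]
Consequently,
\begin{equation}\label{e:pointwise}
\sum_{q\le m\le2q}\cT_m\psi(L)\le6dq\,\rho_s(L^*)^d,\qquad s=1.02\,\kappa Tq^{-1/d}.
\end{equation}

Suppose that $L=[\Lambda'h]$, where $\Lambda'/\Lambda\cong\Z/m\Z$ with $m\in[q,2q]$ and $\|h-I\|\le1/50$. Then $L^*$ is the image of $(\Lambda')^*$ under a linear map which multiplies every length by at least $(2q)^{-1/d}\cdot0.98/1.02$. As $2^{1/d}\cdot1.02^2/0.98\le1.1$, it follows that
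\begin{equation}\label{e:toK}
\rho_s(L^*)\le\rho_S(K),\qquad\text{where }S=1.1\,U\text{ and }K=\kappa(\Lambda')^*.
\end{equation}
As $\Lambda'$ varies, $K$ runs over the sublattices with quotient $\Z/m\Z$ of the sparse lattice $\kappa\Lambda^*$. If $q\ge q_0$, then $m\ge60d^3S^2(6S/5)^d$. Proposition \ref{prop:moment} therefore shows that
\[
\int_X\rho_s(L^*)^d\,\cT_m\psi(L)\,d\mu(L)\le11.
\]
Integrating \eqref{e:pointwise} against $\sum_{m\in\cQ}\cT_m\psi$ proves the second assertion.

For the first, take $q=m=1$ in \eqref{e:pointwise} and \eqref{e:toK}. With Lemma \ref{lem:sparse}(2), this gives $\|\psi\|_2^2\le\|\psi\|_\infty\le6d(\vartheta S)^{d^2}\le U^{2d^2}$.
\end{proof}

\subsection{The density theorem}

Applied to a single modulus, Proposition \ref{prop:second} wastes a factor of about $q$. We can afford this when the depth is large. When the depth is small, the eigenvalues vary slowly with the modulus, and averaging recovers the loss.

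\begin{proof}[Proof of Proposition \ref{prop:density}]
Suppose first that $k\ge d/4$. Let $n$ run over the $d$ smallest integers with $2^n\ge q_0$, so that $2^n\le2^dq_0\le(3U)^{d+2}$. By Lemma \ref{lem:lower}(2) and Proposition \ref{prop:second} with $\cQ=\{2^n\}$,
\[
\|P_k\psi\|_2^2\le16^d\sum_n2^{nk}\|\cT_{2^n}\psi\|_2^2\le66d^2\,16^d\,(3U)^{(d+2)(k+1)}\le(3U)^{(d+2)(k+2)}.
\]
The last exponent is at most $k(d+2)(1+8/d)\le k(d+17)$. As $\cE$ is a contraction which commutes with $P_k$, this case is complete.

Now let $1\le k<d/4$ and put $R=U^{10}$. Write $P_k\psi=\psi'+\psi''$, where $\psi'$ is the part with $|t(\pi)|\le R$ and $\psi''$ is the part with $|t(\pi)|>R$. Since $\tau R^2\ge U^6$ and $d\le U^2$, Lemma \ref{lem:heat} gives
\[
\|\cE\psi''\|_2\le e^{-U^6}U^{d^2}\le1.
\]
Cut $[q_0,2q_0]$ into $\lceil4R\rceil$ intervals of equal length. By the prime number theorem, the set $\cQ$ of primes in one of them satisfies $\#\cQ\gg q_0/(R\log q_0)$. If $|t|\le R$ and $p,p'\in\cQ$, then $|t\log(p/p')|\le1/4$. Lemma \ref{lem:lower}(1) thus shows that
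\[
\Big|\sum_{p\in\cQ}\lambda_\pi(p)\Big|\ge\frac12(2q_0)^{-k/2}\,\#\cQ
\]
for every $\pi$ contributing to $\psi'$. By Proposition \ref{prop:second},
\[
\|\psi'\|_2^2\ll(2q_0)^k\,\frac{dq_0}{\#\cQ}\ll(2q_0)^k\,dR\log q_0\ll(2q_0)^kU^{15}.
\]
Hence $\|P_k\cE\psi\|_2^2\ll(2q_0)^kU^{15}$. For large $d$ this implies the stated bound.
\end{proof}

\subsection{The torus coordinates}

\begin{proof}[Proof of Proposition \ref{prop:torus}]
Put $S=T^{1/3}$, and note that $S\le Q^{1/3}$ and $d\le Q^2$. The characters of $\widehat{L_r}\times\T^d$ are indexed by pairs $(v,l)\in L_r\times\Z^d$. If $v=Q(z+jr/q)$, then by \eqref{e:yr} the corresponding Fourier coefficient of $F_r$ has absolute value
\[
\frac{\rho_S(v)\rho_S(l)}{\varphi(q)}\,\bigg|\sum_{u\in(\Z/q\Z)^\times}e^{2\pi i(j\bar u+(l\cdot r)u)/q}\bigg|,\qquad u\bar u\equiv1\pmod q.
\]
Let $n_1(v)$ and $n_2(l)$ be the additive orders of $j$ and $l\cdot r$ modulo $q$, and let $n$ be their least common multiple. The average over $u$ reduces to an average modulo $n$. By Weil's bound \cite{Est} it is at most $\sigma_0(n)n^{1/2}/\varphi(n)\ll n^{-2/5}\le(n_1n_2)^{-1/5}$, where $\sigma_0$ is the divisor function. Parseval's identity now gives $\|F_r-1\|_2^2\ll a+b+ab$, where
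\[
a=\sum_{0\ne v\in L_r}\rho_S(v)\,n_1(v)^{-2/5},\qquad b=\sum_{0\ne l\in\Z^d}\rho_S(l)\,n_2(l)^{-2/5}.
\]
Since also $\|F_r-1\|_1\le2$, we have $\|F_r-1\|_1\ll(a+b)^{1/2}$. It therefore suffices to prove that $\E a+\E b\ll Q^{-4}$, the expectation being over $r\in\cR_q$. We shall twice use the estimate
\begin{equation}\label{e:neg}
\sigma_0(q)\,\vartheta^dq^{-1/15}\ll(\vartheta Q^{-1/20})^d\ll Q^{-6}.
\end{equation}

We have $n_2(l)^{-2/5}\le q^{-2/5}\gcd(l\cdot r,q)$. For $m\mid q$, the reduction of $r$ modulo $m$ is uniform in $\cR_m$, so Lemma \ref{lem:prob} gives $\Prob(m\mid l\cdot r)\le2|l|/m$. By Lemma \ref{lem:sparse}(3) and \eqref{e:neg},
\[
\E b\le2\sigma_0(q)q^{-2/5}\sum_{l\in\Z^d}|l|\rho_S(l)\le4\sigma_0(q)q^{-2/5}\sqrt d\,S(\vartheta S)^d\ll Q^{-4}.
\]

A vector $v$ with $n_1(v)=m$ has the form $Qw/m$ with $w\in\Z^d$ and $\gcd(w,m)=1$. Such a vector lies in $L_r$ with probability $\varphi(m)/\#\cR_m\le2m^{1-d}$. Putting $\delta=S/Q\le Q^{-2/3}$, we get
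\[
\E a\le2\sum_{m\mid q}m^{3/5-d}\big(\rho_{m\delta}(\Z^d)-1\big).
\]
The term $m=1$ is $\ll de^{-\pi/\delta^2}\ll Q^{-4}$. For $s\le1$ and $|w|\ge1$ we have $\rho_s(w)\le s^6\rho_1(w)$, so the terms with $2\le m\le1/\delta$ contribute at most
\[
2\delta^6\vartheta^d\sum_{m\ge2}m^{7-d}\ll Q^{-4}.
\]
The terms with $m>1/\delta$ contribute at most $2\sigma_0(q)q^{3/5}(\vartheta\delta)^d$, which is acceptable by \eqref{e:neg}.
\end{proof}

\subsection{The threshold}

\begin{proof}[Proof of Corollary \ref{cor:threshold}]
Define $T$ by equality in \eqref{e:hyp}, with $\kappa=1$, and put $\eta=2\sqrt d\,T^{-1+1/d}$. We claim that $\varepsilon(A)\ll\eta$; after enlarging $C$, this is the upper bound in \eqref{e:two}. As $\varepsilon(A)\le1$, we may assume that $\eta\le1/2$ and that $T$ is large enough for Theorem \ref{thm:main} to apply. By \eqref{e:tail} with $s=\sqrt d\,T^{1/d}$, we have $\|h-I\|\le\eta$ outside an event of probability at most $1/T$. In that case $\|g_T-I\|\le4\eta$. By Theorem \ref{thm:main}, there is a coupling in which a $\mu$-random lattice equals $Lg_T$ outside an event of probability at most $1/T$. The claim follows.

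For the lower bound, recall that a Euclidean ball of radius $r$ in $\R^N$ has volume at most $(r\sqrt{2\pi e/N})^N$. Let $0<\varepsilon\le1/2$. If $\|g-I\|\le\varepsilon$ and $1\le u\le1+\varepsilon$, then $\|ug-I\|_{\rm HS}\le3\varepsilon\sqrt d$. So \eqref{e:siegel} gives
\[
\vol\{g\in G:\|g-I\|\le\varepsilon\}\le\frac1{d\varepsilon}\Big(\frac{13\varepsilon}{\sqrt d}\Big)^{d^2}\le\Big(\frac{13\varepsilon}{\sqrt d}\Big)^{d^2-1}.
\]
A coupling as in the definition of $\varepsilon(A)$ forces $D(13\varepsilon/\sqrt d)^{d^2-1}\ge1/2$. This proves \eqref{e:two}.

If $\delta=O(\log d/d)$, then $d^\delta\to1$, and so $x^{1+\delta}/\sqrt d\to\infty$ if and only if $x/\sqrt d\to\infty$. With $x=D^{1/d^2}$, this turns \eqref{e:two} into the stated criterion. Finally, integrating over $0<u\le1$ in \eqref{e:siegel} gives
\[
\vol\{g\in G:\|g\|\le B\}\le d\,(5B/\sqrt d)^{d^2},
\]
and the last assertion follows from the union bound.
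\end{proof}

\section{An application: diameters of random Cayley graphs}

For a lattice $L\subset\R^d$, let $\cov(L)$ be its covering radius in the $\ell^1$-norm, that is, the largest $\ell^1$-distance from a point of $\R^d$ to $L$. The $\ell^1$-ball of radius $r$ has volume $(2r)^d/d!$, so
\begin{equation}\label{e:cov}
\cov(L)\ge\tfrac12(d!)^{1/d}\ge\frac d{2e}\qquad(L\in X).
\end{equation}

A generating $d$-tuple of $A$ is the same thing as a surjection $\Z^d\to A$. If $K$ is its kernel, distances in the Cayley graph are $\ell^1$-distances in $\Z^d/K$. Every point of $\R^d$ is within $\ell^1$-distance $d/2$ of $\Z^d$. Hence, as observed in \cite{MS},
\begin{equation}\label{e:MS}
\cov(K)-d/2\le\diam(A,d)\le\cov(K).
\end{equation}
Each kernel arises from the same number of surjections, so $[K]$ is uniformly distributed on $\cO_A(\Z^d)$.

\begin{corollary}\label{cor:diam2}
With $C$ as in Corollary \ref{cor:threshold}, let $d\ge C$ and $\eta=d\,D(A)^{-1/(d^2+Cd\log d)}$. The random Cayley graph can be coupled with a $\mu$-random lattice $L'$ so that, with probability $1-O(\eta)$,
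\[
\diam(A,d)=|A|^{1/d}\cov(L')\,\big(1+O(\eta)\big).
\]
\end{corollary}

If $A$ can be generated by $m$ elements, then \eqref{e:Dp} and Chebyshev's sum inequality give $D(A)\ge|A|^{d-m}$. For circulant graphs we thus have $\eta\le d\,|A|^{-1/(d+O(\log d))}$, and the hypothesis of Corollary \ref{cor:diam} holds whenever $d\to\infty$ and $|A|^{1/d}/d\to\infty$.

\begin{proof}[Proof of Corollaries \ref{cor:diam2} and \ref{cor:diam}]
We may assume that $\eta$ is small. Corollary \ref{cor:threshold} provides a coupling in which, with probability $1-O(\eta)$, we have $L'=[K]g$ with $\|g-I\|\ll\eta/\sqrt d$. The operator norm of $g-I$ on $\ell^1$ is then $O(\eta)$, and so
\[
\cov(K)=|A|^{1/d}\cov(L')\,\big(1+O(\eta)\big).
\]
By \eqref{e:cov}, the term $d/2$ in \eqref{e:MS} causes a relative error $O(|A|^{-1/d})$. This is $O(\eta)$, since $D(A)\le|A|^d$. Corollary \ref{cor:diam2} follows.

Under the hypothesis of Corollary \ref{cor:diam} we have $\eta\to0$. Ordentlich, Regev and Weiss \cite{ORW} proved that, for any convex body in $\R^d$, a $\mu$-random lattice has covering density $O(d^3)$ with probability tending to $1$ as $d\to\infty$. For the $\ell^1$-ball this says that $(2\cov(L'))^d/d!\ll d^3$. Together with \eqref{e:cov} and Stirling's formula, it shows that $\cov(L')/d\to1/(2e)$ in probability.
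\end{proof}

{\footnotesize
\begin{thebibliography}{BPTW25}

\bibitem[Ajt96]{Ajt} M.~Ajtai, \emph{Generating hard instances of lattice problems}, Proc. 28th ACM Symposium on Theory of Computing (1996), 99--108.

\bibitem[Ban93]{Ban} W.~Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem[Blo23]{Blo} V.~Blomer, \emph{Density theorems for $\GL(n)$}, Invent. Math. \textbf{232} (2023), 783--811.

\bibitem[BPTW25]{BPTW} K.~de Boer, A.~Page, R.~Toma and B.~Wesolowski, \emph{Average hardness of SIVP for module lattices of fixed rank}, arXiv:2511.13659.

\bibitem[COU01]{COU} L.~Clozel, H.~Oh and E.~Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem[DS01]{DS} K.~R. Davidson and S.~J. Szarek, \emph{Local operator theory, random matrices and Banach spaces}, Handbook of the geometry of Banach spaces, Vol.~I, North-Holland, 2001, 317--366.

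\bibitem[EHL23]{EHL} D.~El-Baz, B.~Huang and M.~Lee, \emph{Effective joint equidistribution of primitive rational points on expanding horospheres}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[ELS22]{ELS} D.~El-Baz, M.~Lee and A.~Str\"ombergsson, \emph{Effective equidistribution of primitive rational points on expanding horospheres}, arXiv:2212.07408.

\bibitem[EMSS16]{EMSS} M.~Einsiedler, S.~Mozes, N.~Shah and U.~Shapira, \emph{Equidistribution of primitive rational points on expanding horospheres}, Compos. Math. \textbf{152} (2016), 667--692.

\bibitem[Est61]{Est} T.~Estermann, \emph{On Kloosterman's sum}, Mathematika \textbf{8} (1961), 83--86.

\bibitem[GM03]{GM} D.~Goldstein and A.~Mayer, \emph{On the equidistribution of Hecke points}, Forum Math. \textbf{15} (2003), 165--189.

\bibitem[HKSS25]{HKSS} Z.~Hunter, M.~Kwan, L.~Sauermann and M.~Sawhney, \emph{On random matrices with large corank}, preprint, 2025.

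\bibitem[HO23]{HOT} J.~Hermon and S.~Olesker-Taylor, \emph{Geometry of random Cayley graphs of Abelian groups}, Ann. Appl. Probab. \textbf{33} (2023).

\bibitem[Hun56]{Hun} G.~A. Hunt, \emph{Semi-groups of measures on Lie groups}, Trans. Amer. Math. Soc. \textbf{81} (1956), 264--293.

\bibitem[JK24]{JK} S.~Jana and A.~Kamber, \emph{Optimal Diophantine exponents for $\SL(n)$}, Adv. Math. \textbf{443} (2024).

\bibitem[JS81]{JS} H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981), 499--558.

\bibitem[KKS95]{KKS} J.~Kahn, J.~Koml\'os and E.~Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. \textbf{8} (1995), 223--240.

\bibitem[Lan76]{Lan} R.~P. Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. \textbf{544}, Springer, 1976.

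\bibitem[LLS90]{LLS} J.~C. Lagarias, H.~W. Lenstra, Jr. and C.~P. Schnorr, \emph{Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice}, Combinatorica \textbf{10} (1990), 333--348.

\bibitem[Mac95]{Mac} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mar10]{Mar} J.~Marklof, \emph{The asymptotic distribution of Frobenius numbers}, Invent. Math. \textbf{181} (2010), 179--207.

\bibitem[MS13]{MS} J.~Marklof and A.~Str\"ombergsson, \emph{Diameters of random circulant graphs}, Combinatorica \textbf{33} (2013), 429--466.

\bibitem[MW89]{MW} C.~M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.

\bibitem[Nel59]{Nel} E.~Nelson, \emph{Analytic vectors}, Ann. of Math. \textbf{70} (1959), 572--615.

\bibitem[ORW22]{ORW} O.~Ordentlich, O.~Regev and B.~Weiss, \emph{New bounds on the density of lattice coverings}, J. Amer. Math. Soc. \textbf{35} (2022), 295--308.

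\bibitem[Reg09]{Reg} O.~Regev, \emph{On lattices, learning with errors, random linear codes, and cryptography}, J. ACM \textbf{56} (2009), Art.~34.

\bibitem[Rog55]{Rog} C.~A. Rogers, \emph{Mean values over the space of lattices}, Acta Math. \textbf{94} (1955), 249--287.

\bibitem[Sie45]{Sie} C.~L. Siegel, \emph{A mean value theorem in geometry of numbers}, Ann. of Math. \textbf{46} (1945), 340--347.

\bibitem[SX91]{SX} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[SZ19]{SZ} U.~Shapira and R.~Zuck, \emph{Asymptotic metric behavior of random Cayley graphs of finite abelian groups}, Combinatorica \textbf{39} (2019), 1133--1148.

\end{thebibliography}
}

\end{document}
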